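\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper, hmargin=3.0cm, tmargin=3.2cm, bmargin=3.2cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{quest}[equation]{Question}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\dist}{\operatorname{dist}}
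\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\en}[1]{\|#1\|_{(1)}}

\subjclass{58J50, 58J22, 20F67, 55R40}

\begin{document}

\title[The odd signature operator over hyperbolic groups]{Absolutely continuous spectrum and a vanishing theorem for the odd signature operator over hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed aspherical Riemannian manifold of dimension $2m+1$ with hyperbolic fundamental group, for example a manifold of negative curvature. We prove that the density of states of the operator $\ast d$ on $m$-forms of the universal cover is bounded below by a positive constant on the whole real line. Hence the Hodge Laplacian on $m$-forms has absolutely continuous spectrum $[0,\infty)$, and the middle Novikov-Shubin invariant is at most $1$, which is its value in constant curvature. The same bound holds for every operator of Dirac type with a nonzero higher index. The proof turns Ebert's vanishing argument for the odd signature operator into an inequality: over a hyperbolic group, the higher indices of a unitary are bounded by its $H^{1/2}$-energy. We also show that all higher signature classes of a bundle of odd-dimensional manifolds vanish if the spectral density function of the fibre is $o(\lambda)$.
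\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of results}

Index theory is one of the few general tools which produce spectrum on a noncompact manifold. Let $M$ be a closed Riemannian manifold and let $\tilde M\to M$ be the covering with deck group $G$ classified by a map $\xi:M\to BG$. If a Dirac operator on $\tilde M$ has a nonzero index in the $K$-theory of $C^*_r(G)$, then zero is in its spectrum, and in odd dimensions the spectrum is the whole real line \cite{Roe,Lo2}. By the work of Connes and Moscovici \cite{CM}, this applies to all closed aspherical manifolds whose fundamental group is hyperbolic in the sense of Gromov.

The argument does not tell how much spectrum there is, or of which type it is. Suppose that $M$ is oriented and of dimension $2m+1$. The essential part of the odd signature operator is the self-adjoint operator $\curl$ on the $m$-forms of $\tilde M$, which is $\ast d$ up to a power of $i$. Its square is the Hodge Laplacian on coexact forms. Let $\nu_M$ be its \emph{density of states}: for $S\subset\bR$, the number $\nu_M(S)$ is the von Neumann dimension of the spectral subspace which belongs to $S\setminus\{0\}$. The spectral density function and the middle \emph{Novikov-Shubin invariant} are
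\[
F_M(\lambda):=\nu_M([-\lambda,\lambda]),\qquad
\alpha(M):=\liminf_{\lambda\to0}\frac{\log F_M(\lambda)}{\log\lambda}.
\]
This invariant is called $\alpha_{m+1}$ in \cite{Lu}.

For the real hyperbolic space, harmonic analysis shows that $\nu_M$ has a continuous and strictly positive density \cite{Don,CH}, and so $\alpha(M)=1$ \cite{Lo1}. Much less is known in variable curvature. The number $\alpha(M)$ is a homotopy invariant \cite{GS}, which determines it for manifolds homotopy equivalent to one of constant curvature. For the others, the general lower bounds we know of are those which Gromov \cite{Gro} obtained by the method of Vafa and Witten \cite{VW}, and their exponent grows with the dimension. The spectral type depends on the metric, and there is no Floquet theory for these groups. We know of no result which gives absolutely continuous spectrum for an arbitrary periodic metric, even on the cover of a hyperbolic $3$-manifold.

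So there are two problems: whether the bound $\alpha\le1$ holds for all negatively curved manifolds of odd dimension, and whether absolutely continuous spectrum survives in variable curvature. Our main result answers both in the affirmative.

\begin{thm}\label{main}
Let $G$ be a hyperbolic group, $M$ a closed oriented Riemannian manifold of odd dimension and $\xi:M\to BG$ a map. Suppose that one of the higher signatures $\langle\cL(TM)\,\xi^*u,[M]\rangle$, $u\in H^*(G;\bQ)$, is nonzero. Then there is $c>0$ such that
\[
\nu_M(S)\ge c\Leb(S)
\]
for all Borel sets $S\subset\bR$. In particular, the absolutely continuous spectrum of $\curl$ on $\tilde M$ is $\bR$.
\end{thm}

\begin{cor}\label{aspherical}
Let $M$ be a closed aspherical manifold of dimension $2m+1$ with hyperbolic fundamental group. For every Riemannian metric on $M$, the following holds on the universal cover.
\begin{enumerate}
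\item The Hodge Laplacian on $m$-forms has absolutely continuous spectrum $[0,\infty)$.
\item There is $c>0$ with $F_M(\lambda)\ge c\lambda$ for all $\lambda>0$. Thus $\alpha(M)\le1$.
\end{enumerate}
\end{cor}

The exponent is optimal, by the case of constant curvature. No assumption on the $L^2$-Betti numbers is made. Some hypothesis on the group is necessary, since $F_M(\lambda)$ is a multiple of $\lambda^3$ for a flat $3$-torus. We do not show that the singular spectrum is empty.

Theorem \ref{main} is derived from a statement about general operators. For an operator $D$ of Dirac type on $M$, let $\nu_D$ be the density of states of its lift, and let $\ind_u(D)$ be the higher index which belongs to $u\in H^n(G;\bC)$ (see section \ref{indexsection}).

\begin{thm}\label{dirac}
Let $G$ be hyperbolic and let $D$ be an operator of Dirac type on a closed oriented manifold of odd dimension, with $\ind_u(D)\ne0$ for some $u$. Then $\nu_D\ge c\Leb$ for a constant $c>0$. The same constant works for $D+V$, for every self-adjoint bundle endomorphism $V$.
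\end{thm}

For instance, the spin Dirac operator on the universal cover of a closed negatively curved spin manifold of odd dimension has absolutely continuous spectrum $\bR$. A periodic potential cannot destroy this, however strong it is.

The idea of the proof comes from Ebert's theorem \cite{Eb} that the family index of the odd signature operator on a bundle of closed manifolds is zero. By Hodge theory, the kernel has constant dimension. It can therefore be pushed away from zero, which opens a gap, and an operator with a gap has no index in $K^1$. On an infinite covering there is usually no gap. We show that, for a hyperbolic group, an interval which carries few states \emph{in proportion to its length} is as good as a gap. Read backwards, this gives the theorems above. Read forwards, it extends the vanishing theorem to higher signatures.

\begin{thm}\label{vanishing}
Let $G$ be hyperbolic, let $\pi:E\to X$ be a smooth oriented bundle over a connected base with closed odd-dimensional fibre $Y$, and let $\xi:E\to BG$ be a map. Suppose that the induced covering of $Y$ satisfies $F_Y(\lambda)=o(\lambda)$ as $\lambda\to0$, for example that $\alpha(Y)>1$. Then
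\[
\pi_!\big(\cL(T_vE)\,\xi^*u\big)=0\in H^*(X;\bQ)\qquad\text{for all }u\in H^*(G;\bQ).
\]
\end{thm}

The hypothesis does not depend on the metric, and it is automatic if $G$ is trivial. It cannot be weakened to $O(\lambda)$, as a closed hyperbolic manifold over a point shows. Earlier results of this kind assume a spectral gap \cite{LLP,LLK}, or they concern special classes $u$, such as those of surface groups \cite{Eb2}.

All these results rest on one inequality (Theorem \ref{energy}). If $1+\sum_ga_gg$ is a unitary over a hyperbolic group, then each of its higher indices is at most a constant times $\sum_g(1+|g|)\|a_g\|^2$. The point is that the length $|g|$ enters with the first power, \emph{in every cohomological degree}. For $G=\bZ$, this is the estimate of Boutet de Monvel and Gabber for the degree of a circle map by its $H^{1/2}$-norm \cite[Appendix]{BGP}. Our proof writes the index as a sum over finitely many sectors, in the spirit of Kitaev's formula for the Chern number \cite[Appendix C]{Kit}. That an index can protect absolutely continuous spectrum is known for the one-dimensional edge currents of Hall insulators \cite{ABJ,BW}.

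\subsection{Outline of the paper}
Section \ref{groupsection} shows that the cohomology of a hyperbolic group is represented by cocycles which only depend on a finite partition into sectors. Section \ref{indexsection} recalls what we need from index theory. The inequality is proved in section \ref{energysection}. In section \ref{spectrumsection}, we deduce Theorems \ref{dirac} and \ref{main} and Corollary \ref{aspherical}. Section \ref{familysection} contains the proof of Theorem \ref{vanishing}, and section \ref{evensection} treats manifolds of even dimension.

\section{Background material on hyperbolic groups}\label{groupsection}

The geometric facts in this section are standard, see \cite{GH}. Proposition \ref{cocycles} is an equivariant cochain-level form of the relation between coarse cohomology and the boundary \cite{BM,Roe}, and we prove it in full.

\subsection{Gromov products and sectors}
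Fix a word length $|\cdot|$ on the hyperbolic group $G$, with the left-invariant metric $|x^{-1}y|$. The Gromov product is $(x|y):=\frac12(|x|+|y|-|x^{-1}y|)$. Note that $(x|y)\le(x|x)=|x|$. There is $\delta\ge0$ with
\begin{equation}\label{hyp}
(x|z)\ge\min\{(x|y),(y|z)\}-\delta\qquad\text{for all }x,y,z\in G.
\end{equation}

\begin{lem}\label{counting}
For each $\rho\ge0$, there is a constant $C_\rho$ such that, for all $g\in G$,
\[
1+|g|\le\#\{x\in G:(x|xg)\le\rho\}\le C_\rho(1+|g|).
\]
\end{lem}

\begin{proof}
Put $p=x^{-1}$, so that $(x|xg)=|p|-(p|g)$. Fix a geodesic from $e$ to $g$. This number is zero for the $1+|g|$ points $p$ on the geodesic. For arbitrary $p$, let $q$ be the point on the geodesic with $|q|=\lfloor(p|g)\rfloor$. Then $(p|q)\ge|q|-\delta$ by \eqref{hyp}, and so
\[
|p^{-1}q|\le|p|-|q|+2\delta\le(x|xg)+2\delta+1.
\]
Hence all the points $p$ to be counted are within distance $\rho+2\delta+1$ of the geodesic.
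\end{proof}

Let $r$ be a positive integer. If $|x|\le r$, put $\pi_r(x)=x$. Otherwise let $\pi_r(x)$ be the point of length $r$ on a chosen geodesic from $e$ to $x$. Then $(x|\pi_rx)=\min\{r,|x|\}$. The fibres of $\pi_r$ form a finite partition $\cP_r$ of $G$ into \emph{sectors}. Two different points $x,x'$ of one sector satisfy $(x|x')\ge r$. Therefore \eqref{hyp} gives:
\begin{equation}\label{sector}
\text{if $x,x'$ lie in one sector and }(x|y)\le s<r-\delta,\text{ then }(x'|y)\le s+\delta.
\end{equation}

\subsection{Cocycles of finite type}
By an $n$-cochain, we mean an alternating function $G^{n+1}\to\bC$. The $G$-invariant cochains compute $H^*(G;\bC)$.

\begin{defn}\label{finitetype}
An $n$-cochain $w$ is \emph{of finite type} if
\begin{enumerate}
\item there is a finite partition of $G$ such that $w$ is constant on each product of $n+1$ of its pieces;
\item there is $\rho$ such that $w(x_0,\dots,x_n)=0$ whenever $(x_i|x_j)>\rho$ for all $i,j$, including $i=j$.
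\end{enumerate}
\end{defn}

These cochains form a complex $\cC^*$ of $\bC G$-modules. For $w\in\cC^n$, the sum
\[
(\Sigma w)(x_0,\dots,x_n):=\sum_{g\in G}w(gx_0,\dots,gx_n)
\]
is finite by Lemma \ref{counting}, and it defines an invariant cochain.

\begin{prop}\label{cocycles}
Every class in $H^n(G;\bC)$ is represented by a cocycle of the form $\Sigma w$ with $w\in\cC^n$.
\end{prop}

\begin{proof}
Let $P$ be a contractible Rips complex of $G$. Its simplices are the subsets of diameter at most $R$, for some large $R$. Its finitely supported cochains $C^*_c(P)$ form a bounded complex of projective $\bC G$-modules.

Let $CX^*$ be the complex of those cochains on $G$ which, for every $R'$, vanish on all but finitely many tuples of diameter at most $R'$. It contains $\cC^*$. The complexes $CX^*$ and $C^*_c(P)$ arise by applying $\Hom_G(-,\bC G)$ to two projective resolutions of $\bC$. So the restriction $\res:CX^*\to C_c^*(P)$ is a quasi-isomorphism.

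\textit{Step 1: If $v\in CX^n$ and $r$ is large, then $\pi_r^*v\in\cC^n$ and $\res\pi_r^*v=\res v$.} The first condition of Definition \ref{finitetype} is clear. If all $(x_i|x_j)>r$, then the points $\pi_rx_i$ have length $r$ and products at least $r-2\delta$. So they form a tuple of diameter at most $4\delta$ far from $e$, on which $v$ vanishes. This is the second condition. Now consider a simplex of $P$. If it lies in the ball of radius $r$, then $\pi_r$ fixes it. If not, then the simplex and its image lie outside the ball of radius $r-R$ and have diameter at most $4R+4\delta$. Thus $v$ vanishes on both.

\textit{Step 2: The map $\res:\cC^*\to C^*_c(P)$ is a quasi-isomorphism.} It is surjective in cohomology by step 1. Let $w\in\cC^n$ be a cocycle whose restriction is exact. Then $w=dv$ with $v\in CX^{n-1}$, and so $\pi_r^*w=d\pi_r^*v$ is exact in $\cC^*$ for large $r$. The difference $\pi_r^*w-w$ is the coboundary of the antisymmetrization of
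\[
(x_0,\dots,x_{n-1})\mapsto\sum_i(-1)^iw(x_0,\dots,x_i,\pi_rx_i,\dots,\pi_rx_{n-1}).
\]
This function is constant on products of the pieces of a finite partition. If all $(x_i|x_j)>r$, then all products among the points $x_i$ and $\pi_rx_j$ are at least $r-2\delta$. So the function vanishes there, provided that $r>\rho+2\delta$. Hence $w$ is exact in $\cC^*$.

\textit{Step 3.} As $C^*_c(P)$ is bounded and projective, there is an equivariant cochain map $\sigma:C^*_c(P)\to\cC^*$ such that $\res\circ\sigma$ is equivariantly homotopic to the identity. The sum over translates identifies the coinvariants $C_c^*(P)_G$ with the invariant cochains on $P$, which compute $H^*(G;\bC)$. The map $\Sigma\circ\sigma$ factors through these coinvariants, and the induced map is a right inverse, up to homotopy, of the restriction of invariant cochains from $G$ to $P$. This restriction is an isomorphism in cohomology, and the claim follows.
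\end{proof}

\section{Background material on index theory}\label{indexsection}

\subsection{Invariant operators}
Let $\fh$ be a separable Hilbert space. A $G$-invariant bounded operator $a$ on $\ell^2(G;\fh)$ has a matrix of the form $a(x,y)=a_{x^{-1}y}$, where the $a_g$ are operators on $\fh$. Write $\|a\|$ for the operator norm, and put
\[
\|a\|_{(p)}^2:=\sum_{g\in G}(1+|g|)^p\|a_g\|^2_{\HS}\qquad(p\ge0),
\]
where $\|\cdot\|_{\HS}$ is the Hilbert-Schmidt norm. Thus $\|a\|_{(0)}^2$ is the von Neumann trace of $a^*a$. We call $\en a^2$ the \emph{energy} of $a$. Let $A_0$ be the algebra of those $a$ for which all $a_g$ are Hilbert-Schmidt and almost all are zero. Its norm closure is $A=C^*_r(G)\otimes\mathcal K(\fh)$.

Let $M$ be closed, oriented and of dimension $d$. An operator \emph{of Dirac type} is a formally self-adjoint differential operator $D$ of order one on a Hermitian vector bundle over $M$, whose symbol is a Clifford multiplication. If $d$ is even, we require it to be odd with respect to a grading. Its lift to $\tilde M$ is essentially self-adjoint and is also denoted by $D$.

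Choose a relatively compact measurable fundamental domain $\cF\subset\tilde M$, and let $\fh$ be the space of $L^2$-sections over $\cF$. Then the $L^2$-sections over $\tilde M$ are $\ell^2(G;\fh)$. By compactness of $M$, there is $L\ge1$ with
\begin{equation}\label{lipschitz}
|g|\le L\,(1+\dist(\cF,g\cF))\qquad\text{for all }g\in G.
\end{equation}

The density of states is the measure $\nu_D(S):=\|1_S(D)\|_{(0)}^2$. It satisfies
\begin{equation}\label{weyl}
\|f(D)\|_{(0)}^2=\int|f|^2\,d\nu_D,\qquad\nu_D([-\lambda,\lambda])\le C(1+\lambda)^d.
\end{equation}
We have $\nu_D(S)=0$ if and only if $1_S(D)=0$. So $\nu_D$ is a measure of maximal spectral type, and the absolutely continuous spectrum of $D$ is the support of the absolutely continuous part of $\nu_D$. Finally, $e^{itD}$ has propagation at most $|t|$. For these facts, see \cite{Lu,Roe}.

\subsection{The higher index theorem}
Suppose that $d$ is odd. Let $\chi:\bR\to[0,1]$ be a smooth function which is $0$ near $-\infty$ and $1$ near $+\infty$. The index of $D$ is
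\[
\ind(D):=[e^{2\pi i\chi(D)}]\in K_1(A).
\]
It does not depend on $\chi$, and it does not change if a self-adjoint bundle endomorphism is added to $D$. If $d$ is even, there is an index in $K_0(A)$, for which we give a formula in section \ref{evensection}.

Let $I(D)\in H^{ev}(M;\bQ)$ be the Atiyah-Singer class of $D$. For $u\in H^n(G;\bC)$, put
\[
\ind_u(D):=\langle I(D)\,\xi^*u,[M]\rangle.
\]
This can only be nonzero if $n\equiv d\pmod2$. For the even and the odd signature operator, $I(D)$ is concentrated in degrees $4j$, where it is a nonzero multiple of $\cL_j(TM)$ \cite{APS}.

An invariant $n$-cocycle $u$ defines a cyclic cocycle on $A_0$, namely
\begin{equation}\label{cyclic}
\varphi_u(a^0,\dots,a^n):=\sum_{x_1,\dots,x_n}u(e,x_1,\dots,x_n)\Tr\big(a^0(e,x_1)\,a^1(x_1,x_2)\cdots a^n(x_n,e)\big).
\end{equation}
Suppose that $n\ge1$ and that $\varphi_u$ extends continuously to a Banach algebra $\cB$, where $A_0\subset\cB\subset A$ and $K_*(\cB)\cong K_*(A)$. Then $\varphi_u$ defines a homomorphism $\langle u,-\rangle:K_n(A)\to\bC$ \cite[III.3]{Con}. Up to a nonzero factor which only depends on $n$, its value on the class of an invertible element $v\in1+M_N(\cB)$, or of an idempotent $q\in M_N(\cB^+)$ with scalar part $q_0$, is
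\begin{equation}\label{pairing}
\varphi_u(v^{-1}-1,v-1,\dots,v^{-1}-1,v-1),\qquad\text{resp.}\qquad\varphi_u(q-q_0,\dots,q-q_0).
\end{equation}
The index theorem of Connes and Moscovici states that, with the appropriate choice of this factor,
\begin{equation}\label{indexthm}
\langle u,\ind(D)\rangle=\ind_u(D).
\end{equation}
For even $n$, this is \cite[Theorem 5.4]{CM}, which computes the pairing on a subalgebra of $A_0$. The odd case follows in the usual way by applying the even case to $M\times S^1$, the group $G\times\bZ$ and the algebra $C^\infty(S^1;\cB)$.

\section{The energy estimate}\label{energysection}

From now on, $G$ is hyperbolic. For $S\subset G$, let $1_S$ be the projection onto $\ell^2(S;\fh)$. We say that $S,S'\subset G$ are \emph{$\rho$-separated} if $(x|y)\le\rho$ for all $x\in S$ and $y\in S'$. By Lemma \ref{counting},
\begin{equation}\label{separated}
\|1_S\,a\,1_{S'}\|^2_{\HS}\le C_\rho\en a^2\qquad\text{if $S,S'$ are $\rho$-separated},
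\end{equation}
and
\begin{equation}\label{converse}
\en a^2\le\sum_{(x|y)=0}\|a(x,y)\|^2_{\HS}.
\end{equation}
The norm on the left of \eqref{separated} is the ordinary Hilbert-Schmidt norm on $\ell^2(G;\fh)$.

\subsection{The algebra of operators with finite energy}

\begin{lem}\label{leibniz}
There is a constant $C$, depending only on $G$ and its word length, such that $\en{ab}\le C(\en a\|b\|+\|a\|\en b)$ for all $a,b\in A_0$.
\end{lem}

\begin{proof}
Fix $r>2\delta$. By \eqref{converse}, it is enough to estimate $\|1_Sab1_{S'}\|_{\HS}$ for each of the finitely many pairs of sectors $S,S'\in\cP_r$ which contain points $x\in S$ and $y\in S'$ with $(x|y)=0$. Let $Z:=\{z:(x|z)\le\delta\}$. If $z\notin Z$, then $(z|y)\le\delta$ by \eqref{hyp}. So the pairs $S,Z$ and $G\setminus Z,S'$ are both $2\delta$-separated, by \eqref{sector}. Now apply \eqref{separated} to the two terms of
\[
1_Sab1_{S'}=(1_Sa1_Z)\,b1_{S'}+1_Sa\,(1_{G\setminus Z}b1_{S'}).\qedhere
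\]
\end{proof}

Let $\cB$ be the completion of $A_0$ in the norm $\|a\|+\en a$. By the lemma, it is a Banach $*$-algebra after rescaling the norm, and it is dense in $A$. Induction gives
\begin{equation}\label{powers}
\en{b^{2^j}}\le(2C)^j\|b\|^{2^j-1}\en b.
\end{equation}
Hence the spectral radius of $b$ in $\cB$ is at most $\|b\|$. Since $\cB$ is dense, it follows that $\cB$ is closed under holomorphic functional calculus in $A$. The same holds for matrices, and therefore $K_*(\cB)\cong K_*(A)$.

\subsection{The inequality}

\begin{thm}\label{energy}
Let $n\ge1$. Every class in $H^n(G;\bC)$ has a representative $u$ such that
\[
|\varphi_u(a^0,\dots,a^n)|\le C_u\sum_{k<l}\en{a^k}\en{a^l}\prod_{j\ne k,l}\|a^j\|
\]
for all $a^0,\dots,a^n\in A_0$. The constant does not depend on $\fh$. In particular, $\varphi_u$ extends continuously to $\cB$.
\end{thm}

\begin{proof}
Take $u=\Sigma w$ as in Proposition \ref{cocycles}, and let $\rho$ be as in Definition \ref{finitetype}. Because the $a^j$ are invariant, \eqref{cyclic} unfolds to the finite sum
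\[
\varphi_u(a^0,\dots,a^n)=\sum_{x_0,\dots,x_n}w(x_0,\dots,x_n)\Tr\big(a^0(x_0,x_1)\cdots a^n(x_n,x_0)\big).
\]
Let $r>\rho+(n+2)\delta$. Choose a finite partition of $G$ which refines $\cP_r$, such that $w$ is constant on products of its pieces. Collecting terms, we obtain
\begin{equation}\label{sectorsum}
\varphi_u(a^0,\dots,a^n)=\sum w(S_0,\dots,S_n)\Tr\big(1_{S_0}a^01_{S_1}a^1\cdots1_{S_n}a^n1_{S_0}\big).
\end{equation}
The sum is over those tuples of pieces on which $w$ is nonzero.

Consider such a tuple, with indices read modulo $n+1$, and pick points $x_i\in S_i$. There are $i,j$ with $(x_i|x_j)\le\rho$. We claim that
\[
(x_k|x_{k+1})\le\rho+n\delta
\]
for at least two values of $k$. If $i\ne j$, then by \eqref{hyp} each of the two arcs of the cycle between $i$ and $j$ contains such a step. If $i=j$, then $|x_i|\le\rho$, and we can take $k=i-1$ and $k=i$. These are different because $n\ge1$.

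For these two values of $k$, the sets $S_k,S_{k+1}$ are $(\rho+(n+2)\delta)$-separated, by two applications of \eqref{sector}. So two of the factors $1_{S_k}a^k1_{S_{k+1}}$ in \eqref{sectorsum} are Hilbert-Schmidt operators which obey \eqref{separated}. We estimate the remaining factors by their operator norms. The number of terms in \eqref{sectorsum} only depends on $w$, and so the proof is complete.
\end{proof}

We always use these representatives, so that \eqref{indexthm} applies to $\cB$. By \eqref{pairing}, after changing the constant,
\begin{equation}\label{bound}
|\langle u,[v]\rangle|\le C_u\en{v-1}^2,\qquad|\langle u,[q]\rangle|\le C_u\en{q-q_0}^2
\end{equation}
for each unitary $v\in1+\cB$ if $n$ is odd, and for each projection $q\in M_2(\cB^+)$ if $n$ is even.

\subsection{The energy of a function of a Dirac operator}

\begin{lem}\label{functions}
Let $f$ be a Schwartz function and $p\ge1$. There is a constant $C$, depending only on $f$, $p$ and $d$, with the following property. If $s\in\bR$ and $0<\eta\le1$, then $f((D-s)/\eta)$ lies in $\cB$, and
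\[
\Big\|f\Big(\frac{D-s}\eta\Big)\Big\|_{(p)}^2\le C\Big(\frac L\eta\Big)^p\int\Big(1+\frac{|\lambda-s|}\eta\Big)^{-d-2}d\nu_D(\lambda).
\]
\end{lem}

\begin{proof}
Apply a dyadic partition of unity to the Fourier transform of $f$. This gives $f=\sum_{j\ge0}f_j$, where $\hat f_j$ is supported in $[-2^j,2^j]$, and where every Schwartz seminorm of $f_j$ decays faster than any power of $2^{-j}$. In particular,
\[
|f_j(\lambda)|^2\le C\,4^{-jp}(1+|\lambda|)^{-d-2}.
\]
The operator $a_j:=f_j((D-s)/\eta)$ has propagation at most $2^j/\eta$. By \eqref{lipschitz}, its coefficient at $g$ is zero unless $1+|g|\le3L2^j/\eta$. Thus $a_j\in A_0$, and by \eqref{weyl}
\[
\|a_j\|^2_{(p)}\le\Big(\frac{3L2^j}{\eta}\Big)^p\|a_j\|_{(0)}^2\le C\,2^{-jp}\Big(\frac{3L}\eta\Big)^p\int\Big(1+\frac{|\lambda-s|}\eta\Big)^{-d-2}d\nu_D(\lambda).
\]
Take square roots and sum over $j$. The series $\sum a_j$ converges in the operator norm as well.
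\end{proof}

\section{The spectrum of the odd signature operator}\label{spectrumsection}

\subsection{Operators of Dirac type}
Fix a smooth function $\chi:\bR\to[0,1]$ which is $0$ on $(-\infty,-\frac12]$ and $1$ on $[\frac12,\infty)$, and put
\begin{equation}\label{deff}
f:=e^{2\pi i\chi}-1.
\end{equation}
This function is supported in $[-\frac12,\frac12]$.

\begin{proof}[Proof of Theorem \ref{dirac}]
The degree of $u$ is odd, hence positive. For all $s\in\bR$ and $0<\eta\le1$, the unitary $1+f((D-s)/\eta)$ represents $\ind(D)$. By \eqref{indexthm}, \eqref{bound} and Lemma \ref{functions},
\[
|\ind_u(D)|\le\frac{CL}\eta\int\Big(1+\frac{|\lambda-s|}\eta\Big)^{-d-2}d\nu_D(\lambda).
\]
Here $C$ only depends on $G$, $u$ and $d$. Integrate this over $s$ in a compact interval $J$. The result is
\[
|\ind_u(D)|\Leb(J)\le2CL\int\Big(1+\frac{\dist(\lambda,J)}\eta\Big)^{-d-1}d\nu_D(\lambda).
\]
As $\eta\to0$, the integral tends to $\nu_D(J)$, by \eqref{weyl} and dominated convergence. So
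\[
\nu_D(J)\ge c\Leb(J),\qquad c:=\frac{|\ind_u(D)|}{2CL}.
\]
The inequality extends to open sets, and then to Borel sets by regularity. None of the numbers which make up $c$ changes when $D$ is replaced by $D+V$.
\end{proof}

\subsection{Pushing the kernel away}
Let $d=2m+1$. After multiplication by a suitable power of $i$ in each degree, the Hodge star becomes a self-adjoint involution $\tau$ on complex forms, which satisfies $\tau d=d^*\tau$. The odd signature operator $D$ of \cite{APS} is, up to unitary equivalence and sign, the restriction of $d+d^*$ to the $+1$-eigenspace of $\tau$. We identify this eigenspace with the forms of degree at most $m$, by $\omega\mapsto(\omega+\tau\omega)/\sqrt2$. Then
\[
D=D_0+\curl.
\]
Here $\curl:=\tau d$ on $m$-forms and $\curl:=0$ in lower degrees, and $D_0$ is $d+d^*$ with the component from degree $m$ to degree $m+1$ omitted.

Let $\cH$ be the closure of the space of coexact $L^2$-forms of degree $m$ on $\tilde M$. By the Hodge decomposition, $\cH$ reduces $D$. On $\cH$, the operator $D$ equals $\curl$ and is injective, and its density of states there is $\nu_M$. On $\cH^\perp$, we have $\curl=0$ and $D=D_0$.

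In \cite{Eb}, the kernel is moved by adding a multiple of the projection onto it. That projection need not belong to $A$. We use instead the bundle endomorphism $\Gamma$ which is $(-1)^{m-p}$ on $p$-forms; a similar device appears in \cite{LLP}.

\begin{lem}\label{push}
Let $t\ne0$, and let $k$ be a bounded Borel function which vanishes outside $(-|t|,|t|)$. Then $k(D-t\Gamma)=k(\curl-t)$, and this operator is zero on $\cH^\perp$.
\end{lem}

\begin{proof}
On $\cH$, we have $\Gamma=1$ and $D=\curl$. On $\cH^\perp$, the operators $D=D_0$ and $\Gamma$ anticommute. So $(D-t\Gamma)^2=D^2+t^2\ge t^2$ there, and $k(D-t\Gamma)=0$. Also $k(\curl-t)=k(-t)=0$ on $\cH^\perp$.
\end{proof}

\subsection{Applications of Theorem \ref{dirac}}

\begin{proof}[Proof of Theorem \ref{main}]
We can assume that $u$ is homogeneous. Then $\ind_u(D)\ne0$ for the odd signature operator. By Theorem \ref{dirac}, there is $c>0$ with $\nu_{D-t\Gamma}\ge c\Leb$ for all $t$. Let $S$ be a Borel subset of the open interval between $0$ and $2t$. By Lemma \ref{push},
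\[
\nu_M(S)=\nu_{D-t\Gamma}(S-t)\ge c\Leb(S).
\]
As $t$ varies, these intervals exhaust both half-lines. So $\nu_M\ge c\Leb$. It follows that the absolutely continuous part of $\nu_M$ has density at least $c$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Corollary \ref{aspherical}]
Passing to the orientation cover does not change the universal cover, and it multiplies von Neumann dimensions by at most $2$. So let $M=BG$ be oriented. For a generator $u$ of $H^{2m+1}(G;\bQ)$, the higher signature is $\langle u,[M]\rangle\ne0$, and Theorem \ref{main} applies. This gives the second claim. The first one follows because the Hodge Laplacian is nonnegative and equals $\curl^2$ on $\cH$.
\end{proof}

\section{The vanishing theorem}\label{familysection}

For a family, the interval which replaces the gap has to be chosen for all fibres at once. Hodge theory does this for us near zero, in two ways. First, $\curl=\tau d$ depends on the metric only through the bounded factor $\tau$. Second, the function $F_Y$ can be described in terms of $d$ and the $L^2$-norm alone. Consequently, if two metrics $g,g'$ on $Y$ are bi-Lipschitz equivalent, then
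\begin{equation}\label{dilation}
F_{Y,g'}(\lambda)\le F_{Y,g}(C\lambda)\qquad\text{for all }\lambda\ge0,
\end{equation}
where $C$ only depends on the Lipschitz constant and the dimension; see \cite{GS} or \cite[Chapter 2]{Lu}. This takes the place of the constancy of the kernel dimension in \cite{Eb}.

\begin{proof}[Proof of Theorem \ref{vanishing}]
Let $u$ have degree $n$. The case $n=0$ is the theorem of \cite{Eb}, and so we assume $n\ge1$. Rational homology is spanned by the images of closed stably framed manifolds. We can therefore assume that $X$ is a connected such manifold, of dimension $l$, and that $E\to X$ is a smooth map. It has to be shown that
\[
\kappa:=\langle\cL(T_vE)\,\xi^*u,[E]\rangle=0.
\]
Put $d=\dim Y$. Choose a fibrewise metric, and let $D_x$ and $\curl_x$ be the operators on the covering $\tilde E_x$ of the fibre over $x$.

\textit{Step 1: The family index.} Cover $X$ by finitely many open sets $O_i$, such that the bundle of $G$-manifolds $\tilde E\to X$ is trivial near the closure of each. For $x\in O_i$, we obtain a unitary $T_{i,x}$ from the $L^2$-forms on $\tilde E_x$ to the $L^2$-forms on $\tilde Y$. It is the trivialization, followed by the positive bundle automorphism which corrects the metric and the volume density. Choose smooth functions $\rho_i$ supported in $O_i$ with $\sum\rho_i^2=1$. Then $J_x:=(\rho_i(x)T_{i,x})_i$ is an equivariant isometric embedding into a fixed space $\ell^2(G;\fh)$.

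Let $f$ be the function \eqref{deff} and put $h(\lambda):=f(\lambda-1)$. For $0<\epsilon\le1$, define
\[
W_\epsilon(x):=J_x\,f\big((D_x-\epsilon\Gamma)/\epsilon\big)\,J_x^*=J_x\,h(\curl_x/\epsilon)\,J_x^*.
\]
The two expressions agree by Lemma \ref{push}. The first one shows that, for each $\epsilon$, the family of unitaries $1+W_\epsilon$ represents the family index in $K_1(C(X;A))$.

\textit{Step 2: We have $W_\epsilon(x)\in\cB$, and $\en{W_\epsilon(x)}\to0$ as $\epsilon\to0$, uniformly in $x$.} Write $h(\lambda)=\lambda k(\lambda)$, where $k$ is smooth with compact support. Decompose $k=\sum k_j$ as in the proof of Lemma \ref{functions}. Then $h(\curl_x/\epsilon)$ is the sum of the operators
\[
\epsilon^{-1}\curl_x\,k_j(\curl_x/\epsilon)=\epsilon^{-1}\curl_x\,k_j(D_x/\epsilon).
\]
The right-hand side shows that the $j$th term has propagation at most $2^j/\epsilon$. The left-hand side shows that it vanishes on the kernel of $\curl_x$. Conjugation by $J_x$ preserves $\|\cdot\|_{(0)}$, and \eqref{lipschitz} holds in all the trivializations with a uniform constant. So the proof of Lemma \ref{functions} gives $W_\epsilon(x)\in\cB$ and
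\begin{align*}
\en{W_\epsilon(x)}^2&\le\frac C\epsilon\int\Big(1+\frac{|\lambda|}\epsilon\Big)^{-d-2}d\nu_{E_x}(\lambda)\\
&=C(d+2)\int_0^\infty\frac{F_{E_x}(\epsilon s)}{\epsilon}\,(1+s)^{-d-3}\,ds.
\end{align*}
As $X$ is compact and connected, \eqref{dilation} gives $F_{E_x}(\lambda)\le F_Y(C\lambda)$ for all $x$. The hypothesis and \eqref{weyl} imply that $F_Y(C\epsilon s)/\epsilon$ tends to zero for each $s$, and that it is bounded by a multiple of $(1+s)^{d+1}$. Dominated convergence proves the claim.

\textit{Step 3: The maps $W_\epsilon:X\to A$, $0<\epsilon\le1$, are equicontinuous in the operator norm.} Let $g,g'$ be two metrics on $Y$. The two curl operators on $m$-forms have the same domain, and $\curl_{g'}=K\curl_g$ with $K:=\tau_{g'}\tau_g$. For $z=\pm i$, put $R_g:=(\epsilon^{-1}\curl_g-z)^{-1}$. Then
\[
R_{g'}-R_g=R_{g'}\,(1-K)\,(\epsilon^{-1}\curl_g)R_g.
\]
The norm of this operator is at most $C\|1-K\|$, independently of $\epsilon$, as long as $g$ and $g'$ vary in a compact set. By the Stone-Weierstrass theorem, the operators
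\[
H_{j,\epsilon}(x):=T_{j,x}\,h(\curl_x/\epsilon)\,T_{j,x}^*
\]
are equicontinuous in $x\in O_j$.

The entries of $W_\epsilon(x)$ are $\rho_i(x)\rho_j(x)\,(T_{i,x}T_{j,x}^*)\,H_{j,\epsilon}(x)$. The unitaries $T_{i,x}T_{j,x}^*$ are given by smooth families of diffeomorphisms and bundle maps. So they are norm continuous in $x$ as operators from the Sobolev space $H^1$ to $L^2$. On the other hand, $\|D_xh(\curl_x/\epsilon)\|$ is bounded, and so the $H_{j,\epsilon}(x)$ are uniformly bounded from $L^2$ to $H^1$ by ellipticity. Thus the entries are equicontinuous.

\textit{Step 4: Conclusion.} Let $\cB_\infty$ be the Banach algebra of all sequences $(a_\mu)_{\mu\ge1}$ in $\cB$ for which $\|a_\mu\|$ is bounded and $\en{a_\mu}\to0$. By \eqref{powers}, the spectral radius of such a sequence is at most $\sup_\mu\|a_\mu\|$. By \eqref{pairing} and Theorem \ref{energy}, the components $y_\mu\in K_n(\cB)$ of any class $y\in K_n(\cB_\infty)$ satisfy
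\begin{equation}\label{tozero}
\lim_{\mu\to\infty}\langle u,y_\mu\rangle=0.
\end{equation}

By step 3, there are a finite partition of unity $(\psi_j)$ on $X$ and points $x_j\in X$ such that
\[
V_\mu(x):=\sum_j\psi_j(x)\,W_{1/\mu}(x_j)
\]
satisfies $\|V_\mu(x)-W_{1/\mu}(x)\|\le\frac14$ for all $\mu$ and $x$. By step 2, $V=(V_\mu)$ is a continuous map $X\to\cB_\infty$. The elements $(1+V)^*(1+V)-1$ and $(1+V)(1+V)^*-1$ have spectral radius at most $\frac9{16}$, and so $1+V$ is invertible. It defines a class in $K_1(C(X;\cB_\infty))$. By step 1, every component of this class maps to the family index in $K_1(C(X;A))$.

For any Banach algebra $B$, the Pontrjagin-Thom collapse of the framed manifold $X$ induces a homomorphism $K_1(C(X;B))\to K_{1+l}(B)$, which is natural in $B$. For $B=A$, it is the product with the class of the Dirac operator of $X$. It sends the family index to the index of the product operator $D_E$ on the total space. Because $X$ is framed, $I(D_E)$ is, degree by degree, a nonzero multiple of $\cL(T_vE)$. So $\ind_u(D_E)$ is a nonzero multiple of $\kappa$.

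For $B=\cB_\infty$, we obtain from $1+V$ a class $y\in K_{1+l}(\cB_\infty)$, all of whose components are equal to $\ind(D_E)$ in $K_{1+l}(\cB)\cong K_{1+l}(A)$. If $n\not\equiv1+l\pmod2$, then $\kappa=0$ for degree reasons. Otherwise \eqref{indexthm} and \eqref{tozero} show that $\ind_u(D_E)=0$.
\end{proof}

\section{What happens in even dimensions?}\label{evensection}

In even dimensions, the index is tied to the spectral value zero, and there can be gaps elsewhere. At zero, the exponent $1$ persists.

\begin{thm}\label{even}
Let $G$ be hyperbolic and let $D$ be a graded operator of Dirac type on a closed oriented manifold of even dimension. Suppose that $\ind_u(D)\ne0$ for a class $u$ of positive degree. Then for each $\beta>1$, there is $c>0$ such that $\nu_D([-\lambda,\lambda])\ge c\lambda^\beta$ for all $0<\lambda\le1$.
\end{thm}

\begin{proof}
Let $\gamma$ be the grading. We identify its two eigenspaces in $\fh$ with each other, so that $q_0:=\frac12(1-\gamma)$ is a scalar $2\times2$ matrix. Choose a smooth odd function $\theta:\bR\to[-\pi,\pi]$ which equals $\pi$ on $[1,\infty)$. Since $\gamma$ anticommutes with $D$, the operator $\gamma e^{i\theta(D/\lambda)}$ is a self-adjoint involution. The index of $D$ is $[q]-[q_0]$, where
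\[
q:=\tfrac12\big(1+\gamma e^{i\theta(D/\lambda)}\big).
\]
We have $q-q_0=\gamma a$ with $a:=k(D/\lambda)$ and $k:=\frac12(1+e^{i\theta})$. The function $k$ is supported in $[-1,1]$ and bounded by $1$. So $\|a\|_{(0)}^2\le\nu_D([-\lambda,\lambda])$, while $\|a\|_{(p)}^2\le C\lambda^{-p}$ by Lemma \ref{functions} and \eqref{weyl}. Now \eqref{indexthm}, \eqref{bound} and H\"older's inequality give
\[
|\ind_u(D)|\le C_u\en a^2\le C_u\|a\|_{(0)}^{2-2/p}\|a\|_{(p)}^{2/p}\le C\lambda^{-1}\nu_D([-\lambda,\lambda])^{1-1/p}.
\]
Choose $p$ with $p/(p-1)=\beta$.
\end{proof}

The square of the even signature operator is the Hodge Laplacian. So Theorem \ref{even} and Corollary \ref{aspherical} together give a sharp form of the zero-in-the-spectrum theorem for hyperbolic groups.

\begin{cor}
Every closed aspherical manifold with hyperbolic fundamental group has a nonzero $L^2$-Betti number or a Novikov-Shubin invariant which is at most $1$.
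\end{cor}

The example which shows that the hypothesis of Theorem \ref{vanishing} is sharp uses a class of odd degree. For classes of even degree, our method leaves the following open.

\begin{quest}
Let $G$ be hyperbolic and let $u\in H^*(G;\bQ)$ have even degree. Does Theorem \ref{vanishing} hold for $u$ without any condition on the spectral density of the fibre?
\end{quest}

\end{document}
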